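\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Levi decomposition for arbitrary smooth geometric structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Levi decomposition, pseudogroups, diffeomorphism groups, rigidity of group actions, Poisson structures, Nash--Moser method}

\begin{abstract}
We show that every closed pseudogroup of smooth transformations, such as the symmetries of any smooth geometric structure, has a compact Levi factor at a point. Each compact semisimple algebra of linear parts of infinitesimal symmetries is realized by symmetries which are linear in suitable coordinates, and the maximal compact connected groups of symmetries are conjugate. No regularity, finiteness or cohomological hypothesis is made. The result comes from a stability theorem for compact group actions inside an arbitrary closed subgroup of $\Diff(M)$. That theorem also gives the rigidity of Poisson actions of compact connected groups on compact Poisson manifolds. In the appendix the same method shows that every closed subgroup of $\Diff(M)$, with its path topology, is a topological manifold.
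\end{abstract}

\maketitle

\section{Introduction}

The infinitesimal symmetries of a geometric structure which fix a point often form an infinite-dimensional Lie algebra, of which only the linear parts are easy to compute. The Levi decomposition problem asks whether a semisimple algebra of linear parts comes from an actual algebra of symmetries. When it does, and when that algebra can be linearized, the structure acquires a normal form.

In finite dimension the answer is the theorem of Levi and Malcev: a Levi factor exists and is unique up to conjugation. The proof extends to formal power series, as Cerveau showed for singular foliations \cite{Cerveau} and Wade for Poisson structures \cite{Wade}. Convergence is a different matter. For analytic Poisson structures and Lie algebroids it was established by Zung \cite{Zung}. In the smooth category, for compact semisimple algebras, it was established by Monnier and Zung \cite{MZ}, who extended the linearization theorem of Conn \cite{Conn}.

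The paper \cite{MZ} ends with an abstract Nash--Moser theorem intended for other structures, which was developed further in \cite{MMZ}. To apply it one needs smoothing operators and a tame solution of the linearized problem. For a general structure neither is available. Its symmetries solve differential equations with arbitrary smooth coefficients, and a mollified symmetry is no longer a symmetry. The purpose of the present paper is to show that such hypotheses are unnecessary.

A \emph{pseudogroup} $\cH$ is a set of diffeomorphisms between open subsets of a manifold which contains the identity and is stable under restriction, composition and inversion. It is \emph{closed} if it contains every open embedding which is a $C^\infty$-limit, on compact sets, of elements of $\cH$ with the same domain. The local diffeomorphisms which preserve any given collection of tensor fields, functions, closed sets, distributions, connections or differential operators form a closed pseudogroup.

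Let $\cH$ be a pseudogroup on a neighborhood of $0\in\R^n$. An \emph{infinitesimal symmetry} is a germ of vector field, vanishing at $0$, whose flow for $|t|\le1$ belongs to $\cH$ on some neighborhood of $0$. The linear parts of the infinitesimal symmetries span a Lie algebra $\fl\subset\mathfrak{gl}(n,\R)$. A \emph{local action in $\cH$} of a compact Lie group is a smooth action on a neighborhood of $0$ by elements of $\cH$ which fix $0$.

\begin{thm}\label{thm:levi}
Let $\cH$ be a closed pseudogroup on a neighborhood of $0\in\R^n$.
\begin{itemize}
\item[(i)] For every compact semisimple subalgebra $\fg\subset\fl$ there are smooth coordinates $x_i^\infty=x_i+$ higher order terms in which all the linear vector fields of $\fg$ are infinitesimal symmetries.
\item[(ii)] Two local actions in $\cH$ of a compact connected Lie group which have the same linear part are conjugate near $0$ by an element of $\cH$ tangent to the identity.
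\item[(iii)] There is a local action in $\cH$ of a compact connected Lie group $K_{\max}$ with the following property. Every local action in $\cH$ of a compact connected Lie group is conjugate near $0$, by an element of $\cH$, to one which factors through the action of $K_{\max}$.
\end{itemize}
\end{thm}

For example, take any germ of smooth function, vector field or tensor field. If the linear parts of its infinitesimal symmetries contain $\mathfrak{so}(3)$, then it is invariant under a linear $\mathfrak{so}(3)$ in suitable coordinates, however degenerate or flat it may be. Statements of type (iii) were proved by J\"anich \cite{Janich} and Wall \cite{Wall} for finitely determined germs of functions and maps; theirs include disconnected groups. For a Poisson structure, (i) applies to all Poisson vector fields, Hamiltonian or not. The further fact that a Levi factor of the isotropy algebra can be realized by Hamiltonian functions is the theorem of \cite{MZ}, which we do not reprove.

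Theorem \ref{thm:levi} is deduced from a global statement. Let $M$ be a closed manifold of dimension $n\geq1$, embedded in a Euclidean space $V$, and give $\Diff(M)$ the $C^\infty$ topology. A \emph{path} in a subgroup $H$ is a smooth map $u:[0,1]\times M\to M$ with $u(0)=\Id$ and $u(t)\in H$ for all $t$. Its \emph{end} is $u(1)$. For a path or diffeomorphism $u$, and a diffeomorphism $s$, put
$$
\hat u=u-\Id,\qquad |u|_k=\|\hat u\|_k,\qquad [s]_k=\|s\|_k+\|s^{-1}\|_k .
$$
Here $\|\cdot\|_k$ is the $C^k$-norm of maps from $[0,1]\times M$, or from $M$, to $V$. For a set $\cU$ of paths, or a map $\sigma$ into $\Diff(M)$, we write $|\cU|_k$ and $[\sigma]_k$ for the suprema. We call $\cU$ or $\sigma$ \emph{bounded} if these suprema are finite for every $k$.

\begin{thm}\label{thm:main}
There is an integer $l$, depending only on $n$, with the following property. For all $B,\delta>0$ there is $\eps=\eps(M,B,\delta)>0$ such that the statements below hold for every compact Lie group $K$, every closed subgroup $H\subset\Diff(M)$, and every bounded set $\cU$ of paths in $H$ with $|\cU|_l\le\eps$.
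\begin{itemize}
\item[(i)] Let $\sigma:K\to\Diff(M)$ be a bounded Borel map whose values normalize $H$, with $[\sigma]_l\le B$. Suppose that each $\sigma(g)\sigma(h)\sigma(gh)^{-1}$ is the end of a path in $\cU$. Then there is a smooth action $\rho$ of $K$ such that $\rho(g)\sigma(g)^{-1}\in H$ and $|\rho(g)\sigma(g)^{-1}|_1\le\delta$ for all $g$.
\item[(ii)] Let $\rho,\rho'$ be smooth actions of $K$ such that $\rho(K)$ normalizes $H$ and $[\rho]_l\le B$. Suppose that each $\rho'(g)\rho(g)^{-1}$ is the end of a path in $\cU$. Then $\rho'=\phi\rho\phi^{-1}$ for some $\phi\in H$ with $|\phi|_1\le\delta$.
\end{itemize}
\end{thm}

When $K$ is connected, the paths come from $K$ itself.

\begin{cor}\label{cor:rigid}
Let $\rho$ be a smooth action of a compact connected Lie group $K$ on $M$, and let $\delta>0$. There is a $C^l$-neighborhood $\mathcal W$ of $\rho$ in $C^\infty(K\times M,M)$ such that the following hold for every closed subgroup $H\subset\Diff(M)$.
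\begin{itemize}
\item[(i)] If $\sigma\in\mathcal W$, $\sigma(e)=\Id$ and $\sigma(K)\subset H$, then there is a smooth action $\rho':K\to H$ with $|\rho'(g)\sigma(g)^{-1}|_1\le\delta$ for all $g$.
\item[(ii)] If $\rho$ and an action $\rho'\in\mathcal W$ take values in $H$, then they are conjugate by some $\phi\in H$ with $|\phi|_1\le\delta$.
\end{itemize}
In particular, Poisson actions of compact connected groups on compact Poisson manifolds are rigid.
\end{cor}

For $H=\Diff(M)$, part (ii) is a theorem of Palais \cite{Palais}. For Poisson actions, Ginzburg proved rigidity under smooth deformations \cite{Ginzburg}, and Miranda, Monnier and Zung proved rigidity for Hamiltonian actions of compact semisimple groups \cite{MMZ}. To our knowledge the general Poisson case was open. Examples in Section \ref{sec:germs} show that connectedness is necessary in the corollary, and that Theorem \ref{thm:levi} fails for closed Lie algebras of vector fields which are not invariant under their own flows.

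The method also says something about $H$ itself. Let $E$ be the group of paths in $H$, with the $C^\infty$ topology. Let $H^\circ$ be the group of their ends, with the quotient topology of $E$. The \emph{path topology} of $H$ is the one in which the cosets of $H^\circ$ are open and carry this topology. Some such refinement is unavoidable, since even groups of Poisson diffeomorphisms need not be locally path-connected in the $C^\infty$ topology \cite{Marcut}. The following is a topological form of Cartan's closed subgroup theorem.

\begin{thm}\label{thm:cartan}
For every closed subgroup $H\subset\Diff(M)$, the map $E\to H^\circ$ has continuous local sections. The group $H^\circ$ is either a finite-dimensional Lie group or a topological manifold modelled on separable Hilbert space.
\end{thm}

We do not claim that the charts can be chosen smooth. For smooth charts under additional hypotheses, see \cite{Omori}.

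Our proof starts from the averaging method of Grove, Karcher and Ruh \cite{GKR} and Kazhdan \cite{Kazhdan}. That method requires convex combinations, which a closed subgroup does not have. The new ingredient is that convex combinations can be approximated by long \emph{words} in the values of paths. A word stays in $H$ and loses no derivatives, and its high norms grow only in proportion to its length. The length therefore plays the part of the smoothing parameter in the Nash--Moser method \cite{Hamilton}, and no smoothing operator on $H$ or on its Lie algebra is needed.

Sections \ref{sec:ineq} and \ref{sec:avg} contain the estimates for words. Section \ref{sec:proof} gives the algorithm and proves Theorem \ref{thm:main} and Corollary \ref{cor:rigid}, assuming two technical lemmas which are proved in Section \ref{sec:tech}. Section \ref{sec:germs} deduces Theorem \ref{thm:levi}. The appendix proves Theorem \ref{thm:cartan}.

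\section{Some inequalities for long products}\label{sec:ineq}

A \emph{family} is a smooth map $u:[0,1]\times M\to M$ such that each $u(t)$ is a diffeomorphism. Paths are families, and a diffeomorphism is regarded as a constant family. Families are composed and inverted for each $t$ separately. The letters $C$ and $C_k$ denote constants which may change from line to line. They depend only on $M$, on $k$, and on the bounds called $B$ or $B'$.

We use the following standard inequalities; see the appendix of \cite{Hormander}, or \cite{Hamilton}. First, for $0\le j\le k$,
\begin{equation}\label{eq:interp}
\|f\|_j\le C_k\|f\|_0^{1-j/k}\|f\|_k^{j/k}.
\end{equation}
Next, let $f,g:[0,1]\times V\to V$ have compact support, with $\|g\|_1\le1/2$. Then
\begin{equation}\label{eq:comp}
\|f\circ(\Id+g)\|_k\le C_k\big(\|f\|_k+\|f\|_1\|g\|_k\big),\qquad
\|(\Id+g)^{-1}-\Id\|_k\le C_k\|g\|_k .
\end{equation}
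Finally, for maps $F,G$ between compact manifolds with $C^1$-norms at most $B$,
\begin{equation}\label{eq:comp2}
\|F\circ G\|_k\le C_k(\|F\|_k+\|G\|_k).
\end{equation}
We extend maps from $M$ to $V$ by composing with a tubular projection and multiplying by a fixed cut-off function. This operation is bounded in every $C^k$-norm.

The point of the next lemma is that its constants do not depend on the number of factors.

\begin{lem}\label{lem:word}
There is $\delta_0>0$ with the following property. Let $u_1,\dots,u_m$ be families with $\sum|u_i|_1\le\delta_0$, let $e_i=\pm1$, and let $w=u_1^{e_1}\cdots u_m^{e_m}$. Then
\begin{gather}
|w|_k\le C_k\sum|u_i|_k\qquad(k\ge0),\label{eq:word1}\\
\Big\|\hat w-\sum e_i\hat u_i\Big\|_0\le C\Big(\sum|u_i|_1\Big)^2.\label{eq:word2}
\end{gather}
\end{lem}

\begin{proof}
Extend $\hat u_i$ to $[0,1]\times V$. For small $\delta_0$, adding $\Id$ gives a family of diffeomorphisms of $V$ which restricts to $u_i$ on $M$. Write its $e_i$-th power as $\Id+f_i$. By \eqref{eq:comp}, $\|f_i\|_k\le C_k|u_i|_k$. On $M$ we have $\|f_i-e_i\hat u_i\|_0\le C|u_i|_1^2$, because $(\Id+f)^{-1}=\Id+f'$ implies $f'=-f\circ(\Id+f')$.

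Put $\Id+g_i=(\Id+f_i)\cdots(\Id+f_m)$ and $g_{m+1}=0$. Then
$$g_i=g_{i+1}+f_i\circ(\Id+g_{i+1}).$$
For small $\delta_0$, a descending induction gives $\|g_i\|_1\le C\sum_j|u_j|_1\le1/2$. Hence \eqref{eq:comp} yields
$$\|g_i\|_k\le(1+C_k\|f_i\|_1)\|g_{i+1}\|_k+C_k\|f_i\|_k .$$
The product of the factors $1+C_k\|f_i\|_1$ is at most $\exp(C_k\delta_0)$, which proves \eqref{eq:word1}. Summing the inequalities $\|g_i-g_{i+1}-f_i\|_0\le C\|f_i\|_1\|g_{i+1}\|_0$ proves \eqref{eq:word2}.
\end{proof}

\begin{lem}\label{lem:conj}
Let $s\in\Diff(M)$ with $[s]_3\le B'$. There is a linear operator $T_s$ on $C^0(M,V)$, of norm at most $C$, such that for every family $u$ with $|u|_2\le1$,
$$
|sus^{-1}|_2\le C|u|_2,\qquad
\|\widehat{sus^{-1}}-T_s\hat u\|_0\le C|u|_0^2,\qquad
|sus^{-1}|_k\le C_k(|u|_k+[s]_k).
$$
\end{lem}

\begin{proof}
Let $\tilde s$ be the extension of $s$ to $V$. Then
$$\widehat{sus^{-1}}=\Big(\int_0^1D\tilde s(\Id+\tau\hat u)\,\hat u\,d\tau\Big)\circ s^{-1}.$$
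This gives the first two inequalities, with $T_sf=(D\tilde s\cdot f)\circ s^{-1}$. The third follows from \eqref{eq:comp2}, since $[s]_k$ is bounded below by a positive constant.
\end{proof}

\section{Smoothing and averaging inside a group}\label{sec:avg}

For a path $u$ and an integer $N\ge1$, define
\begin{equation}\label{eq:S}
S_Nu(t)=\prod_{j=N-1}^{0}u\Big(\frac{j+t}{N}\Big)\,u\Big(\frac jN\Big)^{-1},
\end{equation}
with the factor $j=0$ on the right. At $t=0$ every factor is the identity, and at $t=1$ the product telescopes. Thus $S_Nu$ is a path with the same end as $u$, and it lies in every subgroup which contains $u$. The case $p=1$ of the next lemma says that it is close to the straight segment from $\Id$ to $u(1)$.

\begin{lem}\label{lem:S}
There is $\delta_1>0$ with the following property. Let $u_1,\dots,u_p$ be paths with $|u_i|_2\le\eta$, where $pN\eta\le\delta_1$. Let $\lambda_i\ge0$ and $\sum\lambda_i=1$. Then the path
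$$b(t)=S_Nu_1(\lambda_1t)\cdots S_Nu_p(\lambda_pt)$$
satisfies
\begin{gather}
|b|_k\le C_k\,pN\max_i|u_i|_k,\label{eq:S1}\\
\Big\|\hat b(t)-t\sum\lambda_i\hat u_i(1)\Big\|_0\le C\Big(\frac\eta N+p^2N^2\eta^2\Big).\label{eq:S2}
\end{gather}
\end{lem}

\begin{proof}
The path $b$ is a word with $2pN$ letters. Each letter is obtained from some $u_i$ by an affine change of $t$ of slope at most $1$, which does not increase the norms. So \eqref{eq:S1} follows from \eqref{eq:word1}.

By \eqref{eq:word2}, $\hat b(t)$ differs by at most $Cp^2N^2\eta^2$ from $\sum_i\ell_i(\lambda_it)$, where
$$\ell_i(\tau)=\sum_{j=0}^{N-1}\Big[\hat u_i\Big(\frac{j+\tau}N\Big)-\hat u_i\Big(\frac jN\Big)\Big].$$
Since $\hat u_i(0)=0$, we have
$$\ell_i(\tau)-\tau\hat u_i(1)=\sum_{j=0}^{N-1}\Big[\hat u_i\Big(\frac{j+\tau}N\Big)-(1-\tau)\hat u_i\Big(\frac jN\Big)-\tau\hat u_i\Big(\frac{j+1}N\Big)\Big].$$
Each bracket is an error of linear interpolation, of size at most $C\tau\eta/N^2$. Therefore $\|\ell_i(\lambda_it)-\lambda_it\hat u_i(1)\|_0\le C\lambda_i\eta/N$. Summing over $i$ gives \eqref{eq:S2}.
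\end{proof}

\begin{lem}\label{lem:avg}
Let $\cU$ be a bounded set of paths in $H$, with $|\cU|_2\le\eta$, $\eta>0$, and with $N^{n+1}\eta$ sufficiently small. Let $f$ belong to the closed convex hull of $\{\hat u(1):u\in\cU\}$ in $C^0(M,V)$. Then there is a path $b$ in $H$, of the form given in Lemma \ref{lem:S} with $u_i\in\cU$ and $p\le CN^n$, such that
$$|b|_k\le C_kN^{n+1}|\cU|_k,\qquad\|\hat b(1)-f\|_0\le C\Big(\frac\eta N+N^{2n+2}\eta^2\Big).$$
\end{lem}

\begin{proof}
Choose a finite convex combination $f_1$ of the $\hat u(1)$ with $\|f-f_1\|_0\le\eta/N$. Choose also a $1/N$-net in $M$ with at most $CN^n$ points. By Carath\'eodory's theorem there is a convex combination $f_2=\sum_{i=1}^p\lambda_i\hat u_i(1)$, with $p\le CN^n$, which agrees with $f_1$ on the net. Both $f_1$ and $f_2$ are $C\eta$-Lipschitz, so $\|f_1-f_2\|_0\le C\eta/N$. Now apply Lemma \ref{lem:S}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

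We first describe one step of the algorithm. It depends on an integer $N$ and on a positive number $\eta\ge|\cU|_3$. Put
$$D=2n+3,\qquad\Delta=\frac\eta N+N^{2D}\eta^2 .$$
Integrals over $K$ are taken with respect to the Haar probability measure.

\medskip
\emph{The step in case} (i). Let $c(g,h)=\sigma(g)\sigma(h)\sigma(gh)^{-1}$ be the defect of $\sigma$, and let $u_{g,h}\in\cU$ be a path with this end. No measurability is required of $u_{g,h}$. Put
$$\beta(g)=\int_K\hat c(g,k)\,dk\in C^0(M,V).$$
The map $\beta$ is Borel. Its values lie in the closed convex hull of Lemma \ref{lem:avg}, which is compact by Ascoli's theorem. Divide $K$ into finitely many Borel sets on each of which $\beta$ oscillates by at most $\eta/N$, and apply Lemma \ref{lem:avg} at one point of each set. We obtain paths $b_g$ in $H$ such that $g\mapsto b_g$ is Borel, takes finitely many values, and satisfies
\begin{equation}\label{eq:b}
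\|\hat b_g(1)-\beta(g)\|_0\le C\Delta .
\end{equation}
Replace $\sigma$ by $\sigma^+(g)=b_g(1)^{-1}\sigma(g)$. This is again a Borel map whose values normalize $H$. Its defect $c^+(g,h)$ is the end of the path
\begin{equation}\label{eq:w1}
w_{g,h}=b_g^{-1}\cdot\big(\sigma(g)\,b_h\,\sigma(g)^{-1}\big)^{-1}\cdot u_{g,h}\cdot b_{gh},
\end{equation}
which lies in $H$.

\medskip
\emph{The step in case} (ii). Here we write $\sigma=\sigma^+=\rho$, and only $\rho'$ is modified. The defect is $c(g)=\rho'(g)\rho(g)^{-1}$, the end of some $u_g\in\cU$. Put $\beta=\int_K\hat c(k)\,dk$. By Lemma \ref{lem:avg} there is a path $b$ in $H$ with $\|\hat b(1)-\beta\|_0\le C\Delta$. Replace $\rho'$ by $b(1)^{-1}\rho'\,b(1)$. The new defect $c^+(g)$ is the end of the path
\begin{equation}\label{eq:w2}
w_g=b^{-1}\cdot u_g\cdot\big(\rho(g)\,b\,\rho(g)^{-1}\big),
\end{equation}
which lies in $H$.

\medskip
In both cases the ends of the paths $w$ are much smaller than the old defects, but the paths themselves are not. So we straighten them, and replace $\cU$ by
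$$\cU^+=\{S_{N^{n+2}}\,w\},$$
where $w$ runs over the paths \eqref{eq:w1} or \eqref{eq:w2}. The new defects are ends of paths in $\cU^+$. Put
$$R_k=|\cU|_k+[\sigma]_k,\qquad R_k^+=|\cU^+|_k+[\sigma^+]_k.$$

\begin{lem}\label{lem:step}
For every $B'$ there is $\delta_2>0$ such that, if $[\sigma]_3\le B'$ and $N^D\eta\le\delta_2$, then the step is well defined and, for all $k$ and all the paths $b$ used in it,
\begin{equation}\label{eq:step}
|b|_k\le C_kN^D|\cU|_k,\qquad|\cU^+|_0\le C\Delta,\qquad R_k^+\le C_kN^DR_k .
\end{equation}
\end{lem}

The exponent $D$ in the last inequality does not depend on $k$. This is what makes the iteration converge. Set
\begin{equation}\label{eq:param}
a=2D+2,\qquad\theta=1+\frac1{2a},\qquad l=12a(a+1),\qquad N_{j+1}=\lceil N_j^\theta\rceil,
\end{equation}
where $N_0$ is a large integer. We assume that $N_{j+1}\ge2N_j$ for all $j$, which holds for large $N_0$. Denote by $\sigma_j$, $\cU_j$, $R_{k,j}$ the data after $j$ steps, and by $b_j$ any of the paths $b$ used in the following step.

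\begin{lem}\label{lem:iter}
Suppose that $N_0$ is large enough, depending only on $M$ and $B$, and that $\eps\le N_0^{-a}$. Then the step can be performed for every $j\ge0$, with $N=N_j$ and $\eta=\eta_j=CN_j^{-a+1/4}$, and
\begin{equation}\label{eq:iter}
|\cU_j|_0\le N_j^{-a},\qquad R_{l,j}\le N_j^{a^2},\qquad|b_j|_3\le N_j^{-1}.
\end{equation}
Moreover, for every $k$ there is a constant $A_k$, which may depend on the initial data but not on $j$, such that $|b_j|_k\le A_kN_j^{-1}$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In case (i) we have $\sigma_{j+1}(g)=\phi_j(g)\sigma(g)$, where
$$\phi_j(g)=b_{j,g}(1)^{-1}\cdots b_{0,g}(1)^{-1}\in H .$$
Since $\sum N_j^{-1}\le2/N_0$, Lemma \ref{lem:word} shows that the $\phi_j(g)^{\pm1}$ are bounded in every $C^k$-norm and that $|\phi_j(g)|_1\le C/N_0$. These sequences are Cauchy in the $C^0$-norm, hence in every $C^k$-norm by \eqref{eq:interp}. As $H$ is closed, $\phi_j(g)$ converges to some $\phi(g)\in H$. For large $N_0$ we have $|\phi(g)|_1\le\delta$.

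The defects of $\sigma_j$ tend to the identity, so $\rho(g)=\phi(g)\sigma(g)$ is a homomorphism. It is Borel, being a pointwise limit of Borel maps. A Borel homomorphism between Polish groups is continuous \cite[9.10]{Kechris}. A continuous action of a Lie group by smooth diffeomorphisms is smooth \cite[Chapter V]{MoZi}. This proves (i).

In case (ii), the products $b_0(1)\cdots b_j(1)$ converge in the same way to some $\phi\in H$ with $|\phi|_1\le\delta$. The defects tend to the identity, so $\phi^{-1}\rho'\phi=\rho$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rigid}]
Since $K$ is compact and connected, it is the image under $\exp$ of a compact subset $\Xi$ of its Lie algebra. For (i) and (ii) respectively, use the paths
$$
t\mapsto\sigma(g)\,\sigma(\exp t\xi)\,\sigma(g\exp t\xi)^{-1},\qquad
t\mapsto\rho'(\exp t\xi)\,\rho(\exp t\xi)^{-1},
$$
with $g\in K$ and $\xi\in\Xi$. They lie in $H$ and form bounded sets. Their $C^l$-norms tend to $0$ when $\sigma$ or $\rho'$ tends to $\rho$ in the $C^l$ topology. So Theorem \ref{thm:main} applies with $B=[\rho]_l+1$. The last assertion holds because the Poisson diffeomorphisms form a closed subgroup.
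\end{proof}

\section{Proof of the technical lemmas}\label{sec:tech}

\begin{proof}[Proof of Lemma \ref{lem:step}]
For small $\delta_2$, Lemma \ref{lem:avg} applies and gives $|b|_k\le C_kN^{n+1}|\cU|_k$. This proves the first inequality of \eqref{eq:step}. Lemmas \ref{lem:conj} and \ref{lem:word}, applied to \eqref{eq:w1} or \eqref{eq:w2}, give
\begin{equation}\label{eq:wbounds}
|w|_2\le CN^{n+1}\eta,\qquad|w|_k\le C_kN^{n+1}R_k .
\end{equation}

We now show that $|c^+|_0\le C\Delta$. Below, $O(\cdot)$ refers to the $C^0$-norm.

In case (i), the same two lemmas and \eqref{eq:b} give
\begin{equation}\label{eq:lin}
\hat c^+(g,h)=-\beta(g)-T_{\sigma(g)}\beta(h)+\hat c(g,h)+\beta(gh)+O(\Delta).
\end{equation}
The definition of $c$ implies the identity
$$\sigma(g)\,c(h,k)\,\sigma(g)^{-1}=c(g,h)\,c(gh,k)\,c(g,hk)^{-1}.$$
Hence
$$T_{\sigma(g)}\hat c(h,k)=\hat c(g,h)+\hat c(gh,k)-\hat c(g,hk)+O(\eta^2).$$
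Integrate in $k$ and use the invariance of the Haar measure. We obtain
$$T_{\sigma(g)}\beta(h)=\hat c(g,h)+\beta(gh)-\beta(g)+O(\eta^2).$$
So the main terms in \eqref{eq:lin} cancel.

In case (ii) we have $\hat c^+(g)=-\beta+\hat c(g)+T_{\rho(g)}\beta+O(\Delta)$. The identity
$$c(gk)=c(g)\cdot\rho(g)c(k)\rho(g)^{-1}$$
gives, after integration in $k$, $\beta=\hat c(g)+T_{\rho(g)}\beta+O(\eta^2)$. Again the main terms cancel.

Finally, apply Lemma \ref{lem:S} to $w$, with $p=1$ and with $N^{n+2}$ in place of $N$. This is allowed because $N^{n+2}|w|_2\le CN^D\eta$. By \eqref{eq:wbounds},
$$
|S_{N^{n+2}}w|_0\le|c^+|_0+C\Big(\frac\eta N+N^{2D}\eta^2\Big)\le C\Delta,\qquad
|S_{N^{n+2}}w|_k\le C_kN^DR_k .
$$
By \eqref{eq:comp2} and \eqref{eq:word1} we also have $[\sigma^+]_k\le C_k([\sigma]_k+\sup|b|_k)\le C_kN^DR_k$. This proves the other two inequalities.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:iter}]
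Choose $B'$, depending on $M$ and $B$, such that $[\phi s]_3\le B'$ whenever $[s]_3\le B$ and $|\phi^{\pm1}|_3\le1$. We prove \eqref{eq:iter} by induction. Its first two inequalities hold for $j=0$ if $N_0$ is large.

Suppose that the first $j$ steps have been performed, that \eqref{eq:iter} holds for the indices less than $j$, and that its first two inequalities hold for $j$. Write $N=N_j$. Since $\sum_{i<j}|b_i|_3\le2/N_0$, Lemma \ref{lem:word} gives $[\sigma_j]_3\le B'$. By interpolation,
$$|\cU_j|_3\le CN^{-a+3(a+a^2)/l}=CN^{-a+1/4}=\eta_j .$$
Thus $N^D\eta_j\le CN^{-D-7/4}$. For large $N_0$, Lemma \ref{lem:step} applies and gives $|b_j|_3\le N^{-1}$.

Since $2D=a-2$, we have
$$|\cU_{j+1}|_0\le C\big(N^{-a-3/4}+N^{-a-3/2}\big).$$
On the other hand, $N_{j+1}^{-a}\ge2^{-a}N^{-a-1/2}$. Hence $|\cU_{j+1}|_0\le N_{j+1}^{-a}$ for large $N_0$. Since $\theta a^2=a^2+D+1$, we also have
$$R_{l,j+1}\le CN^{D+a^2}\le N^{\theta a^2}\le N_{j+1}^{a^2}.$$
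The conditions on $N_0$ do not depend on $j$, so \eqref{eq:iter} is proved.

Now let $k\ge1$ be arbitrary. By Lemma \ref{lem:step}, passing from $j$ to $j+1$ multiplies the ratio $R_{k,j}/N_j^{a^2}$ by at most $C_k/N_j$. This factor is less than $1$ for large $j$, so the ratio is bounded in $j$. Use this bound with $k'=4ka(a+1)$ in place of $k$, and interpolate between the orders $0$ and $k'$. We obtain $|\cU_j|_k\le A_k'N_j^{-a+1/4}$ for some constant $A_k'$. The first inequality of \eqref{eq:step} then gives $|b_j|_k\le A_kN_j^{-1}$.
\end{proof}

\section{The case of germs}\label{sec:germs}

We begin by checking that the algorithm is local.

\begin{lem}\label{lem:local}
In the situation of Theorem \ref{thm:main}, write $\sigma=\rho$ in case {\rm(ii)}, and suppose that $H$ and all the $\sigma(g)$ fix a point $p\in M$. Let $\cH$ be a closed pseudogroup on an open subset of $M$. Suppose that $\cH$ contains the restrictions to $\{x\in M:|x-p|<r\}$ of all the $\sigma(g)$ and all the $u(t)$, $u\in\cU$.

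If $\eps$ is small enough, depending only on $M,B,\delta,r$, then there is a $\rho$-invariant neighborhood of $p$ on which all the $\rho(g)$ in case {\rm(i)}, and $\phi$ in case {\rm(ii)}, belong to $\cH$.
\end{lem}

\begin{proof}
Let $\rho$ be the limit action in case (i), and the given action in case (ii). Put
$$\Omega_s=\{x\in M:\ |\rho(g)x-p|<s\text{ for all }g\in K\}.$$
These are $\rho$-invariant open neighborhoods of $p$. Call a diffeomorphism \emph{$s$-admissible} if its restriction to $\Omega_s$ belongs to $\cH$. Call it \emph{$\tau$-close} if it has the form $\psi\rho(g)$ with $|\psi|_0\le\tau$.

The maps $\rho(g)$ are $C$-Lipschitz. Hence a $\tau$-close diffeomorphism and its inverse both map $\Omega_s$ into $\Omega_{s+C\tau}$. It follows that a word $\psi_1^{\pm1}\cdots\psi_m^{\pm1}$, in which each $\psi_i$ is $s$-admissible and $\tau_i$-close, is $(s-C\sum\tau_i)$-admissible.

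By \eqref{eq:iter}, $\sigma_j(g)$ is $2/N_j$-close. The step with $N=N_j$ forms the words $b$, then the words $w$ and $\sigma_{j+1}(g)$, and then the words $S_{N^{n+2}}w$. For each of these words, the letters satisfy
$$\sum\tau_i\le C(N_j^D\eta_j+N_j^{-1})\le C/N_j .$$
By induction, all the $\sigma_j(g)$, all the $b_j(t)$, and all the values of paths in $\cU_j$ are $(r-C/N_0)$-admissible. After enlarging $C$, the same is true of the products $b_0(1)\cdots b_j(1)$ in case (ii). Take $N_0$ so large that $C/N_0<r/2$, and pass to the limit on $\Omega_{r/2}$, using that $\cH$ is closed.
\end{proof}

From now on $\cH$ is as in Theorem \ref{thm:levi}. Let $\cG$ be the group of germs at $0$ of the elements of $\cH$ which fix $0$. A \emph{smooth family in $\cG$} is a smooth map $P\times U\to\R^n$ whose slices belong to $\cH$ and fix $0$. Here $U$ is a neighborhood of $0$, and $P$ is a compact ball, cube or product of such.

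Let $\cN\subset\cG$ be the set of germs which can be joined to $\Id$ by a smooth one-parameter family in $\cG$ whose members are all tangent to the identity. It is a normal subgroup. If all the members of a smooth family are tangent to the identity and one of them lies in $\cN$, then they all do.

Conjugation by $\cG$ preserves the set of infinitesimal symmetries. Hence $\fl$ is stable under conjugation by $\exp(tA)$ whenever $A$ is the linear part of an infinitesimal symmetry. Differentiating in $t$ shows that $\fl$ is a Lie algebra, as stated in the introduction.

Choose infinitesimal symmetries $X_1,\dots,X_m$ whose linear parts $A_1,\dots,A_m$ form a basis of $\fl$. Let $\tilde L$ be the simply connected Lie group with Lie algebra $\fl$. Near its identity element, define a smooth family in $\cG$ by
$$s\big(\exp(t_1A_1)\cdots\exp(t_mA_m)\big)=\exp(t_1X_1)\cdots\exp(t_mX_m).$$
The germs $s(g)s(h)s(gh)^{-1}$ are tangent to the identity, depend smoothly on $(g,h)$, and equal $\Id$ at $(e,e)$. So they lie in $\cN$, and $s$ is a local homomorphism into $\cG/\cN$. By the monodromy principle \cite[Chapter II, \S VII]{Chevalley} it extends to a homomorphism $\tilde L\to\cG/\cN$.

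Composing this homomorphism with the linear part gives the natural map $\tilde L\to GL(n,\R)$, so its kernel is discrete. Its image $\Gamma\subset\cG/\cN$ is therefore a connected Lie group with Lie algebra $\fl$. We denote the linear part by $\lambda:\Gamma\to GL(n,\R)$, and regard $s$ as defined near the identity of $\Gamma$.

\begin{prop}\label{prop:lift}
Every compact subgroup $K\subset\Gamma$ has a local action in $\cH$ with linear part $\lambda|_K$.
\end{prop}

\begin{proof}
We may assume that $\lambda(K)\subset O(n)$. Let $W$ be a compact neighborhood of $e$ in the interior of the domain of $s$. Divide $K$ into finitely many Borel sets $K_i\subset g_iW$, and choose germs $\psi_i\in\cG$ representing the $g_i$. Put $\sigma_i(g)=\psi_i\,s(g_i^{-1}g)$, and let $\sigma=\sigma_i$ on $K_i$. The class of $\sigma_i(g)$ modulo $\cN$ is $g$.

For each triple $(i,j,k)$, the germs $c(q)=\sigma_i(g)\sigma_j(h)\sigma_k(gh)^{-1}$, where $q=(g,h)$, lie in $\cN$. They depend smoothly on $q$ in a neighborhood of the compact set
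$$\{(g,h)\in g_iW\times g_jW:\ gh\in g_kW\}.$$
Cover this set by finitely many small closed coordinate balls. On such a ball, with center $q_0$, choose a family $u_0(t)$ from $\Id$ to $c(q_0)$ as in the definition of $\cN$, and put
$$u_q(t)=c\big(q_0+t(q-q_0)\big)\,c(q_0)^{-1}\,u_0(t).$$
Only finitely many compact smooth families are involved. So on one fixed ball around $0$, all the $\sigma(g)$ and $u_q(t)$ belong to $\cH$ and are bounded in every $C^k$-norm, and every defect of $\sigma$ is the end of some $u_q$. All the $u_q(t)$ are tangent to the identity at $0$.

Conjugate everything, including $\cH$, by a homothety of large ratio. We may then assume that $\sigma(g)-\lambda(g)$ and $u_q-\Id$ are as small as we like in the $C^l$-norm on the ball $B_4$ of radius $4$. Let $\chi_1$ and $\chi_2$ be cut-off functions, equal to $1$ on $B_3$ and $B_1$, and supported in $B_4$ and $B_2$, respectively. Put
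$$\tilde\sigma(g)=\lambda(g)+\chi_1\cdot(\sigma(g)-\lambda(g)).$$
The defect $\tilde c(q)$ of $\tilde\sigma$ agrees with that of $\sigma$ on $B_2$. It is therefore the end of
$$\tilde u_q(t)=\Id+\chi_2\cdot(u_q(t)-\Id)+t(1-\chi_2)\cdot(\tilde c(q)-\Id).$$

All these maps extend to diffeomorphisms of $M=S^n=\R^n\cup\{\infty\}$. Let $H\subset\Diff(S^n)$ be the closed subgroup of diffeomorphisms which fix $0$ and are tangent to the identity there. Then $\tilde\sigma$ is a bounded Borel map whose values normalize $H$, and $[\tilde\sigma]_l$ is bounded independently of the homothety. The $\tilde u_q$ form a bounded set of paths in $H$, with arbitrarily small $C^l$-norm. On $B_1$ all these maps belong to $\cH$. Theorem \ref{thm:main}(i) and Lemma \ref{lem:local} now give a local action $\rho$ in $\cH$ with $\rho(g)\in H\tilde\sigma(g)$. Its linear part is $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:levi}]
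We use Bochner's linearization: a local action $\rho$ of a compact group, with linear part $\lambda$, is linear in the coordinates $\int\lambda(g)^{-1}\rho(g)x\,dg$, which are tangent to the identity.

(i) The simply connected group with Lie algebra $\fg$ is compact. It maps onto a compact subgroup $K\subset\Gamma$ with Lie algebra $\fg$. Apply Proposition \ref{prop:lift} to $K$ and linearize the resulting action.

(ii) We may assume that the first action $\rho$ is linear and orthogonal. The second is then $\rho'=\psi\rho\psi^{-1}$ near $0$, for some germ $\psi$ tangent to the identity, which need not lie in $\cH$. After a homothety and a cut-off, $\psi$ extends to a diffeomorphism of $S^n$ arbitrarily $C^l$-close to $\Id$. So $\rho'$ extends to an action on $S^n$ arbitrarily $C^l$-close to $\rho$. The paths $\rho'(\exp t\xi)\rho(\exp t\xi)^{-1}$ lie in the group $H$ of the previous proof, and they belong to $\cH$ on $B_1$. Apply Theorem \ref{thm:main}(ii) and Lemma \ref{lem:local}.

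(iii) Let $K_{\max}$ be a maximal compact subgroup of $\Gamma$. It is connected, and every compact subgroup of $\Gamma$ is conjugate into it \cite{Iwasawa}. Let $\rho_{\max}$ be its local action given by Proposition \ref{prop:lift}.

Let $\rho$ be any local action in $\cH$ of a compact connected group $K$. Its generators are infinitesimal symmetries, so their linear parts lie in $\fl$. Hence for $g$ near $e$ there is $\kappa(g)\in\Gamma$ near $e$, depending smoothly on $g$, with the same linear part as $\rho(g)$. The germs $\rho(g)s(\kappa(g))^{-1}$ lie in $\cN$. As $K$ is connected, reduction of $\rho$ modulo $\cN$ is therefore a continuous homomorphism $\kappa:K\to\Gamma$.

After conjugating $\rho$ by an element of $\cG$, we may assume that $\kappa(K)\subset K_{\max}$. Then $\rho$ and $\rho_{\max}\circ\kappa$ have the same linear part, and they are conjugate by (ii).
\end{proof}

We end with the two examples announced in the introduction.

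\medskip
\emph{Corollary \ref{cor:rigid} fails for finite groups.} Let $f_1,f_2,\dots$ be nonzero smooth functions on $\R/\mathbb Z$, with disjoint supports contained in a proper arc, such that $f_j\to0$ in $C^\infty$. Let $\Lambda$ be the group of all smooth functions of the form $\sum n_jf_j$ with $n_j\in\mathbb Z$. The maps $(x,y)\mapsto(\pm x+f(y),y)$, $f\in\Lambda$, form a closed subgroup $H$ of $\Diff(\R^2/\mathbb Z^2)$. The involutions $(f_j(y)-x,y)$ converge to $(-x,y)$. None of them is conjugate to it in $H$, because $f_j\notin2\Lambda$.

\medskip
\emph{A closed Lie algebra of vector fields need not have a Levi factor.} Let $\mathfrak{su}(2)$ act linearly on $\mathbb C^2$. Let $J$ be the space of smooth real functions on $\mathbb C^2$ which are flat along the line $P=\{z_2=0\}$. Choose a $1$-form $\alpha$, flat at $0$, which equals $e^{-1/|z|}\,d\arg z_1$ near $P\setminus\{0\}$. On $\mathbb C^2\times\R$, with last coordinate $y$, consider the vector fields
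$$\xi+(\alpha(\xi)+f)\,\partial/\partial y,\qquad\xi\in\mathfrak{su}(2),\ f\in J .$$
They form a closed Lie algebra, because $d\alpha(\xi,\xi')\in J$, and their linear parts include $\mathfrak{su}(2)$. A subalgebra lifting $\mathfrak{su}(2)$ would define, on every small sphere $S^3$, a closed $1$-form which agrees with $\alpha$ along the circle $S^3\cap P$. This is impossible, since $\alpha$ has a nonzero period on that circle.

\section{Appendix: a closed subgroup theorem}

In this appendix we prove Theorem \ref{thm:cartan}. The group $E$ of paths in $H$ is Polish, and so is its quotient $H^\circ$ by the closed normal subgroup of loops. The map $E\to H^\circ$ is open. Let $\fh$ be the set of vector fields on $M$ whose flows lie in $H$. The first lemma is a standard consequence of product formulas; compare \cite{Omori}.

\begin{lem}\label{lem:E}
The set $\fh$ is a closed vector space, and $u\mapsto\partial_tu\circ u^{-1}$ is a homeomorphism from $E$ onto the Fr\'echet space $C^\infty([0,1],\fh)$.
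\end{lem}

\begin{proof}
Let $v$ be a path in $H$ and $X=\partial_tv(0)$. For small $s>0$, the Euler approximations $v(s/N)^N$ converge uniformly to $\exp(sX)$. By Lemma \ref{lem:word} they are bounded in every $C^k$-norm, so they converge in $C^\infty$. Hence $X\in\fh$.

Taking $v(s)=\exp(sX)\exp(sY)$ shows that $\fh$ is a vector space. Taking $v(s)=u(t+\kappa s)u(t)^{-1}$, with a small $\kappa\ne0$ of suitable sign, shows that the generator of any $u\in E$ takes values in $\fh$. Conversely, the flow of a time-dependent vector field $X_t\in\fh$ over a short interval is, by the same argument, a $C^\infty$-limit of products of the $\exp(\tau X_{t_i})$. So it lies in $H$. The closedness of $\fh$ and the continuity of the inverse map follow from the continuous dependence of flows on vector fields.
\end{proof}

Keep the parameters \eqref{eq:param}, and let $U\subset H^\circ$ be the open set of ends of paths $u$ with $|u|_l<N_0^{-a}$.

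\begin{lem}\label{lem:major}
There are continuous functions $A_k:U\to(0,\infty)$, $k>l$, such that every $h\in U$ is the end of a path $u$ in $H$ with $|u|_l\le N_0^{-a}$ and $|u|_k\le A_k(h)$ for all $k>l$.
\end{lem}

\begin{proof}
Suppose that $A_i$ has been chosen for $l<i<k$ in such a way that, for every $h\in U$, the set
$$P(h)=\{u\in E:\ u(1)=h,\ |u|_l<N_0^{-a},\ |u|_i<A_i(h)\text{ for }l<i<k\}$$
is nonempty. Since $E\to H^\circ$ is open, the function $h\mapsto\inf_{u\in P(h)}|u|_k$ is upper semicontinuous. A partition of unity gives a continuous function $A_k$ which is strictly larger, and the induction continues.

For a given $h$ we thus have paths which satisfy any finite number of the required bounds. By Ascoli's theorem, a subsequence of them converges in $C^\infty$. The limit is a path in $H$ which satisfies all the bounds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cartan}]
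We construct continuous maps $b_j:U\to E$, and put
$$F_0(h)=h,\qquad F_{j+1}(h)=b_j(h)(1)^{-1}F_j(h).$$
The induction hypothesis is that there are continuous positive functions $A_{k,j}$ on $U$, $k>l$, such that each $F_j(h)$ is the end of a path $u$ in $H$ with
\begin{equation}\label{eq:ind}
|u|_0\le N_j^{-a},\qquad|u|_l\le N_j^{a^2},\qquad|u|_k\le A_{k,j}(h)\quad(k>l).
\end{equation}
This path need not depend continuously on $h$. For $j=0$ the hypothesis is Lemma \ref{lem:major}.

Write $N=N_j$, and let $\eta=\eta_j$ and $\Delta$ be as before, so that $|u|_3\le\eta$. Fix a $1/N$-net in $M$ with at most $CN^n$ points. Define a continuous map $\Phi:U\to\R^d$ whose coordinates are the following:
\begin{itemize}
\item the components of $(N/\eta)\widehat{F_j(h)}$ at the points of the net;
\item the numbers $\log A_{k,j}(h)$ for $l<k\le l+j$.
\end{itemize}
Since $j\le N$, we have $d\le CN^n$. Let $(\lambda_\alpha)$ be the barycentric partition of unity of a locally finite triangulation of $\R^d$ whose stars have diameter at most $1$. At most $d+1$ of the $\lambda_\alpha$ are nonzero at any point.

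For each $\alpha$ such that $\lambda_\alpha\circ\Phi\not\equiv0$, choose a point $h_\alpha$ where this function is positive, and a path $u_\alpha$ which satisfies \eqref{eq:ind} for $h_\alpha$. Order the indices once and for all, and put
$$b_j(h)(t)=\prod_\alpha S_Nu_\alpha\big(\lambda_\alpha(\Phi(h))\,t\big).$$
The product is locally finite, so $b_j:U\to E$ is continuous.

Suppose that $\lambda_\alpha(\Phi(h))>0$. Then $|\Phi(h)-\Phi(h_\alpha)|\le1$, and therefore
\begin{equation}\label{eq:active}
\|\hat u_\alpha(1)-\widehat{F_j(h)}\|_0\le C\eta/N,\qquad
|u_\alpha|_k\le3A_{k,j}(h)\quad(l<k\le l+j).
\end{equation}
Lemmas \ref{lem:S} and \ref{lem:word} give $|F_{j+1}(h)|_0\le C\Delta$. Let $u$ satisfy \eqref{eq:ind} for $h$. The path $u^+=S_{N^{n+2}}(b_j(h)^{-1}u)$ ends at $F_{j+1}(h)$. As in the proof of Lemma \ref{lem:step}, it satisfies
$$|u^+|_0\le C\Delta,\qquad|u^+|_k\le C_kN^{n+2}\big(|b_j(h)|_k+|u|_k\big).$$
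In particular $|u^+|_l\le CN^{D+a^2}$. The computation in the proof of Lemma \ref{lem:iter} now gives the first two inequalities of \eqref{eq:ind} for $j+1$, and also $|b_j(h)|_3\le N_j^{-1}$. The third inequality holds with the continuous function
$$A_{k,j+1}(h)=C_kN^{n+2}\big(|b_j(h)|_k+A_{k,j}(h)\big).$$
This completes the induction.

By \eqref{eq:active} and \eqref{eq:S1}, $A_{k,j+1}\le C_kN_j^DA_{k,j}$ as soon as $j\ge k-l$. Hence, for each $k$, the functions $A_{k,j}/N_j^{a^2}$ are locally bounded on $U$, uniformly in $j$. Interpolate the norms of the $u_\alpha$ as at the end of Section \ref{sec:tech}, using \eqref{eq:active} for large $j$. It follows that the functions $N_j|b_j(h)|_k$ are locally bounded, uniformly in $j$.

By Lemma \ref{lem:word} and \eqref{eq:interp}, the products $b_0(h)\cdots b_j(h)$ converge in $E$, locally uniformly in $h$. Since $F_j(h)\to\Id$ uniformly, the limit is a path with end $h$. This is a continuous section over $U$, and its translates give local sections everywhere.

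The section identifies $U$ with a retract of an open subset of $E$. By Lemma \ref{lem:E}, $E$ is homeomorphic to a Fr\'echet space, so $U$ is an absolute neighborhood retract. This property is local among metrizable spaces \cite{Hu}, so $H^\circ$ has it too. By the theorem of Dobrowolski and Toru\'nczyk \cite{DT}, a Polish group which is an absolute neighborhood retract is either a finite-dimensional Lie group or a manifold modelled on $\ell^2$.
\end{proof}

\end{document}
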